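# Uncomputability of the Rate–Distortion Region for Two Descriptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we show that the multiple description problem with two descriptions has no computable solution. No algorithm approximates the minimum sum rate to within any fixed number of bits, even for a uniform source, zero–one distortion measures, and a lossless central decoder. In particular, there is no single-letter formula with computable cardinality bounds. We also show, by an elementary argument, that the excess rate of the Zhang–Berger scheme can exceed the optimum by an arbitrary factor. For achievability, we let different source letters share the cost of one correlation between the two descriptions. For the converse, we prove that every near-optimal code shares costs along a graph on the source letters, and we apply the undecidability theorem for subgroup tests. The same construction shows that the parallel repetition exponent of a game with independent questions is uncomputable.

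## I. Introduction

In this paper, we consider a node that describes a memoryless sequence over two noiseless links to three destinations, which observe the first link, the second link, and both links, respectively. Such a node arises in multicast relay networks. Extending a result of Kang and Ulukus [2], Lee and Chung [1] showed that decoding followed by compression is optimal for a class of tree networks with one destination. For several destinations their bounds need not meet, because different destinations prefer different quantizers. A relay that serves the three destinations above must solve a two-description problem.

El Gamal and Cover [3] gave the first general inner bound for this problem. It is tight for the quadratic Gaussian source [4], when there is no excess rate [5], [6], and when one side decoder recovers a function of the source [7]. Zhang and Berger (ZB) [8] enlarged it by adding a common layer; see also [9], [10]. Structured codes improve on layered random codes for three or more descriptions [11]. To our knowledge, it has remained open whether the ZB region is optimal for two descriptions [12, Ch. 13], and whether any computable characterization exists.

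Uncomputability is known for channels with memory [13], and Agarwal [14] asked whether it occurs in memoryless networks. Exact solvability problems for network coding and entropy functions are undecidable [15], [16], but those results do not exclude approximation.

We answer both questions about two descriptions in the negative. There are two main ingredients.

- **Achievability:** At each letter, the two side decoders must output adjacent vertices of a random graph. Adjacency costs mutual information between the descriptions. A vertex has room for the data of several letters, so these letters can output the same edge and pay for it once. This kind of sharing comes from the counterexamples of Fortnow and Feige to perfect parallel repetition [21].

- **Converse:** We show that exact duplication is the only way to obtain this saving. A near-optimal code therefore defines permutations of the source letters. Local consistency checks then force these permutations to pass a subgroup test in the sense of Bowen, Chapman, Lubotzky, and Vidick [18], [19].

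Several tools in the converse are adapted from earlier work. The graph is a non-malleable two-source extractor [23]. Lemma 6 combines the counting method of [24] with a conditioning step similar to the one in lifting theorems [25]. The recovery of permutations is related to the stability of approximate Boolean homomorphisms [26].

Section II gives the model, and Section III states the results. Sections IV and V prove the two halves of the main theorem. Section VI treats the ZB region and repeated games, and Section VII concludes.

Logarithms are to base 2, and $[1:n]=\{1,\dots,n\}$. Constants in $O(\cdot)$ are absolute. The symbol $\delta$ denotes a bound of the form $C\epsilon^{\gamma}$, with absolute constants $C,\gamma>0$ that may change from line to line. We write $u\lesssim v$ for $u\le v+\delta$, and $u\approx v$ for $|u-v|\le\delta$.

## II. Model

A two-description problem consists of a finite memoryless source $S$ and three distortion measures $d_0,d_1,d_2$ with finite reconstruction alphabets. A code maps $S^n$ to indices $J_1\in[1:2^{nR_1}]$ and $J_2\in[1:2^{nR_2}]$. The decoders output $\hat S_1^n(J_1)$, $\hat S_2^n(J_2)$, and $\hat S_0^n(J_1,J_2)$.

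A rate pair is *achievable at level $D$* if, for some sequence of codes, all three expected per-letter distortions have limit superior at most $D$. Let $R(D)$ be the infimum of $R_1+R_2$ over such pairs.

We call a problem *simple* if:

- $S$ is a uniform binary string and $d_0$ is the Hamming distortion;
- $d_1$ and $d_2$ take values in $\{0,1\}$;
- every source symbol has a zero-distortion reconstruction under each of $d_1$ and $d_2$.

For a simple problem, the least sum rate in the ZB region at level zero is
$$R_{\rm ZB}=H(S)+\min\big[I(U;S)+I(\hat S_1;\hat S_2|U)\big],\tag{1}$$
where the minimum is over all $p(u,\hat s_1,\hat s_2|s)$ with zero distortion [12, Ch. 13].

A *game* $G$ has two questions $a,b$, which are independent uniform binary strings, and two finite answer sets $\mathcal A,\mathcal B$. Each question has a nonempty set of *legal* answers. Each pair $(\alpha,\beta)\in\mathcal A\times\mathcal B$ is either *accepted* or *rejected*. A round is won if both answers are legal and the pair is accepted.

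Let $\omega(G^n)$ be the largest probability of winning $n$ independent rounds with answers $\alpha^n(a^n)$ and $\beta^n(b^n)$. By supermultiplicativity, the *repetition exponent* is
$$e(G)=\lim_n-\tfrac1n\log\omega(G^n)=\inf_n-\tfrac1n\log\omega(G^n).$$

A *test* consists of integers $g,r\ge1$ and a family $\mathcal T$ of subsets of $\mathcal W$. Here $\mathcal W$ is the set of elements of length at most $r$ in the free group on $s_1,\dots,s_g$. In an action of this group on a finite nonempty set, a point $j$ *passes* if $\{w\in\mathcal W:wj=j\}\in\mathcal T$.

We use two known theorems.

**Theorem A ([18], [19]).** *An algorithm maps each Turing machine $M$ to a test and a rational $\lambda>0$ with the following properties. If $M$ halts, there is a finite action in which every point passes. Otherwise, at least a fraction $\lambda$ of the points fail in every finite action.*

This is the reduction from tailored games to subgroup tests in [18], composed with the main theorem of [19]. A test in [18] draws one of finitely many challenges. We require a point to pass all challenges of positive probability, which preserves both conclusions.

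**Theorem B (Friedgut, Kalai, and Naor [20]).** *If $f:\{0,1\}^N\to\{0,1\}$ has Fourier weight $w$ above level one, then $f$ differs from a Boolean function of at most one coordinate on a fraction $O(w)$ of the inputs.*

## III. Main Results for Two Descriptions

**Theorem 1.** *An algorithm maps each Turing machine $M$ and positive integer $\Delta$ to a simple problem, an integer $R^*$, and a rational $D>0$ such that*
$$R(0)\le R^*\ \text{ if $M$ halts},\qquad R(D)\ge R^*+\Delta\ \text{ if $M$ does not halt}.$$

**Corollary 1.** *Fix a positive integer $\Delta$.*

1. *For every algorithm that enumerates valid lower bounds on $R(0)$, there is a simple problem on which all its bounds are below $R(0)-\Delta$.*
2. *No algorithm approximates $R(0)$ to within $\Delta$ bits on all simple problems.*
3. *For every computable rule that chooses a block length $k$ from the problem, the $k$-letter ZB scheme loses more than $\Delta$ bits on some simple problem.*

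*Proof.* Suppose the first claim fails. Apply Theorem 1 with gap $\Delta+1$ and wait for a lower bound larger than $R^*$. This recognizes exactly the machines that do not halt, which is impossible.

An approximation within $\Delta$ gives a lower bound within $2\Delta$, so the first claim implies the second.

By the support lemma, the $k$-letter version of (1) is the minimum of an explicit continuous function over a rational polytope. It is therefore computable, and the third claim follows from the second. ∎

*Remark 1.* The alphabets in Theorem 1 grow with $M$. The theorem does not exclude formulas for particular sources, or formulas with unbounded auxiliary variables such as those in [17].

The next result uses neither Theorem A nor Theorem B.

**Theorem 2.** *For every integer $k\ge2$, there are a simple problem and a number $c\ge k$ such that*
$$R(0)\le H(S)+2c/k,\qquad R_{\rm ZB}\ge H(S)+c/2.$$

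Raz [22] proved that $e(G)>0$ whenever $\omega(G)<1$. Our construction shows that the value of this exponent cannot be computed.

**Theorem 3.** *For any fixed $\Delta$, no algorithm approximates $e(G)$ to within $\Delta$ on all games with independent uniform questions.*

## IV. Achievability

Fix a small $\epsilon>0$ such that $1/\epsilon$ is an integer, and fix an integer $k\ge2$. Let $\mu\ge2/\epsilon$ and $c$ be multiples of $1/\epsilon$. Put
$$m=\mu c,\qquad K=(k+\epsilon)\mu+1,\qquad \eta=\epsilon/K.$$
We always take $c\ge K^2/\epsilon^2$. A *packet* consists of $k$ *fields* of $m$ bits each and a *tag* of $\epsilon m$ bits. Its length is $(K-1)c$.

### 1) Graph generation

We use a bipartite graph $E$ whose two sides are copies of the set of packets. The following lemma is proved in Appendix A.

**Lemma 1.** *For fixed $\epsilon,k,\mu$ and all sufficiently large $c$, there is a graph $E$ with these properties.*

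- **(G1)** *Given any left packet and any $k$ fields, one of the first $2^{(1+\epsilon)c}$ tags completes these fields to an adjacent right packet.*
- **(G2)** *Any $K$ distinct packets on one side have fewer than $K^2$ common neighbors.*
- **(G3)** *Let $L=2^{3c}$. Take at most $L$ pairs $(x_i,x_i')$ of left packets such that the sets $\{x_i,x_i'\}$ are disjoint, and likewise pairs $(z_j,z_j')$ of right packets. For $q=1,2$, at most $2L^22^{-qc}$ index pairs $(i,j)$ make $\{(x_i,z_j),(x_i',z_j')\}$ a $q$-element subset of $E$.*

These properties can be checked in finite time. Thus an arbitrarily large $c$ and a suitable $E$ can be found by enumeration.

### 2) The game of a test

Fix a test and let $\nu=|\mathcal W|$. Take $k=2$, $\mu=5\nu/\epsilon^2$, and $\ell=c/\epsilon$.

A *table* is a map $t:\mathcal W\to\{0,1\}^{2\ell}$. For a generator $s$, a triple $(s,t,t')$ is *consistent* if $t(ws)=t'(w)$ whenever $w,ws\in\mathcal W$. A tag has $5\nu\ell$ bits, which suffices to encode a triple.

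The game has $2g$ *ports*, namely $(s,+)$ and $(s,-)$ for each generator $s$. A question assigns an $m$-bit string to every port, and an answer assigns a packet to every port. An answer is legal if it contains the question string in the first field at each $+$ port and in the second field at each $-$ port.

A pair $(\alpha,\beta)$ is accepted if the following conditions hold.

- **(A1)** At every port, the packets of $\alpha$ and $\beta$ are adjacent in $E$.
- **(A2)** There is a table $t$ such that, for every $s$, the tags of $\alpha$ at $(s,+)$ and $(s,-)$ are consistent triples of the forms $(s,t,\cdot)$ and $(s,\cdot,t)$, respectively.
- **(A3)** The string $t(1)$ begins with the first $\ell$ bits of the packet of $\alpha$ at $(s_1,+)$, and $\{w:t(w)=t(1)\}\in\mathcal T$.

### 3) The source of a game

A distortion measure cannot compare the outputs of the two side decoders. We enforce acceptance by making a rejected pair repeat a long source string in both descriptions.

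Given any game, put $h_0=\log(|\mathcal A||\mathcal B|)$ and $\Lambda=\lceil3h_0/\eta\rceil$. The source is $S=(a,b,W)$, where $W$ contains an independent uniform $\Lambda$-bit string $W_{\alpha\beta}$ for each rejected pair $(\alpha,\beta)$.

Decoder 1 has zero distortion if it outputs an answer $\alpha$ that is legal for $a$, together with all the strings $W_{\alpha\,\cdot}$. Decoder 2 has zero distortion if it outputs an answer $\beta$ that is legal for $b$, together with all the strings $W_{\cdot\,\beta}$. Every other output has distortion one. With Hamming distortion at the central decoder, this is a simple problem.

### 4) Encoding and decoding

**Lemma 2.** *Suppose that for some $n$ there are maps $\alpha^n(a^n)$ and $\beta^n(b^n,\pi)$, with $\pi\in[1:2^{n\kappa}]$, such that for every $(a^n,b^n)$ some $\pi$ wins all $n$ rounds. Then $R(0)\le H(S)+\kappa$ and $e(G)\le\kappa$.*

*Proof.* The encoder chooses the first winning $\pi$ and forms the corresponding zero-distortion reconstructions. All pairs are accepted, so the two reconstructions contain disjoint parts of $W^n$. Hence
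$$I(\hat S_1^n;\hat S_2^n)=I(\alpha^n;\beta^n)\le I(a^n;b^n,\pi)\le n\kappa.$$

Now apply lossless coding over many blocks of length $n$. Description 1 carries $\hat S_1^n$. Description 2 carries $\hat S_2^n$, and also describes $S^n$ conditionally on both reconstructions. The total length per block is
$$H(\hat S_1^n)+H(\hat S_2^n)+H(S^n|\hat S_1^n,\hat S_2^n)=nH(S)+I(\hat S_1^n;\hat S_2^n).$$

For the game, guessing $\pi$ uniformly wins with probability at least $2^{-n\kappa}$. ∎

### 5) Analysis for a halting machine

Suppose every point passes the test in an action on $[1:n]$. The graph joining $j$ to all points $wj\ne j$, $w\in\mathcal W$, has degree less than $\nu$. Color it properly with $\nu$ colors.

The *name* of $j$ consists of the first $\ell$ bits of $a_{j,s_1,+}$, followed by the color of $j$. Let $t_j(w)$ be the name of $wj$. Then $t_j(w)=t_j(1)$ exactly when $wj=j$, and each triple $(s,t_j,t_{sj})$ is consistent.

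For each $(j,s)$, form the left and right packets
$$\big(a_{j,s,+},\ a_{sj,s,-},\ (s,t_j,t_{sj})\big),\qquad \big(b_{j,s,+},\ b_{sj,s,-},\ \pi_{j,s}\big),$$
where (G1) supplies a tag $\pi_{j,s}$ that makes them adjacent. Use this same edge at port $(s,+)$ of round $j$ and at port $(s,-)$ of round $sj$.

All rounds are won, and the tags $\pi_{j,s}$ require $(1+\epsilon)cgn$ bits in total. Lemma 2 gives
$$R(0)\le R^*:=H(S)+(1+\epsilon)cg,\qquad e(G)\le(1+\epsilon)cg.\tag{2}$$

## V. Lower Bound

We begin with two lemmas and a corollary.

**Lemma 3.** *For the source of a game, suppose $\hat S_1^n,\hat S_2^n$ have zero distortion, and let $U$ satisfy*
$$I(U;S^n)+I(\hat S_1^n;\hat S_2^n|U)\le nh_0.$$
*Then the expected fraction of rejected rounds is at most $\eta$.*

**Lemma 4.** *Let $k=2$ and $N\ge2$. Let $X=(X_i)$ and $Z=(Z_i)$ be jointly distributed $N$-tuples of left and right packets. For each $i$, let $a_i$ and $b_i$ be specified fields of $X_i$ and $Z_i$. Suppose*
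$$H(a),H(b)\ge(m-c)N,\quad I(X;Z)\le(\tfrac12+\epsilon)cN,\quad \sum_i{\rm P}\{(X_i,Z_i)\notin E\}\le\eta N.\tag{3}$$
*Then there is a random involution $\sigma$ of $[1:N]$ such that*
$$I(\sigma;X)\le cN,\qquad \sum_i{\rm P}\{\sigma i=i\ \text{ or }\ X_{\sigma i}\ne X_i\}\le\delta N.$$

Lemma 3 is proved in Appendix B. Lemma 4 is proved at the end of this section.

**Corollary 2.** *In the game of a test, let $\alpha^n,\beta^n$ be legal answers to random questions $a^n,b^n$. Suppose that*
$$H(a^n),H(b^n)\ge2gn(m-c),\qquad I(\alpha^n;\beta^n)\le(1+2\epsilon)cgn,$$
*and that the expected fraction of rejected rounds is at most $\eta$. Then there is an action on $[1:n]$ in which at most a fraction $gr\nu\delta$ of the points fail.*

*Proof.* Apply Lemma 4 to the $N=2gn$ ports. It gives $\sigma$ with $H(a|\sigma)\ge(m-2c)N$.

We first bound chance coincidences. Let $u_1,\dots,u_p$ be $l$-bit strings with $H(u|\sigma)\ge pl-2cN$, and let $\tau$ be a permutation determined by $\sigma$. Put $B=\{j:\tau j\ne j,\ u_{\tau j}=u_j\}$. Given $\sigma$ and $B$, at least $|B|/2$ of the strings are determined by the others. Since $H(B)\le p$,
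$${\rm E}|B|\le2(2cN+p)/l.\tag{4}$$
In particular, the expected number of ports with $\sigma i\ne i$ and $a_{\sigma i}=a_i$ is $O(\epsilon N)$.

Define $sj=j'$ whenever $\sigma(j,s,+)=(j',s,-)$, and extend these partial injections to permutations by a fixed rule. Call $(j,s)$ *good* if $\sigma(j,s,+)=(sj,s,-)$, the left packets at these two ports are equal, and rounds $j$ and $sj$ are accepted.

Suppose $i=(j,s,+)$ satisfies $X_{\sigma i}=X_i$ and $a_{\sigma i}\ne a_i$, with both ports in accepted rounds. Equality of the tags shows that $\sigma i$ belongs to the generator $s$. The inequality $a_{\sigma i}\ne a_i$ shows that its sign is $-$. Hence $(j,s)$ is good. The expected number of pairs that are not good is therefore at most $\delta N$.

Let $t_j$ be the table of an accepted round $j$. For a good pair, $(s,t_j,t_{sj})$ is consistent. If all paths traced from $j$ by words in $\mathcal W$ use only good pairs, induction on the word length gives
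$$t_j(w)=t_{wj}(1)\qquad(w\in\mathcal W).$$
Each pair that is not good spoils this condition for at most $r\nu$ points.

By (A3), an unspoiled point $j$ passes unless $t_{wj}(1)=t_j(1)$ for some $w$ with $wj\ne j$. Such an equality is a coincidence between two $\ell$-bit question prefixes. By (4), its expected count is $O(\epsilon N)$ for each $w$.

Thus the expected failing fraction is at most $gr\nu\delta$. The action depends only on $\sigma$, and some value of $\sigma$ does at least as well as the average. ∎

We can now complete the proof of Theorem 1. Take the test and $\lambda$ from Theorem A. Choose $\epsilon$ so that the bound in Corollary 2 is less than $\lambda$. This is an effective choice because the constants in $\delta$ are absolute. Choose $c$ and $E$ with $\epsilon cg\ge\Delta+2$. Finally, choose a rational $0<D<1/12$ with
$$h_2(6D)+6D\,H(S)\le1,$$
where $h_2$ is the binary entropy function.

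If $M$ halts, (2) applies. Conversely, suppose $R(D)<R^*+\Delta$. Take a code with sum rate at most $R^*+\Delta$ and all three distortions at most $2D$.

Let $\Xi$ record the positions where some decoder errs, together with the source symbols there. Then $H(\Xi)\le n$, and $(J_1,J_2,\Xi)$ determines $S^n$. Using $\Xi$, both side decoders can repair their outputs to have zero distortion. The repaired outputs satisfy
$$I(\hat S_1^n;\hat S_2^n)\le I(J_1,\Xi;J_2,\Xi)\le n\big(R^*+\Delta+2-H(S)\big)\le(1+2\epsilon)cgn.$$

The right side is at most $nh_0$. Lemma 3 with constant $U$, followed by Corollary 2, gives an action whose failing fraction is less than $\lambda$. Hence $M$ halts. This proves Theorem 1. ∎

### Proof of Lemma 4

Write $h(\cdot)=H(\cdot)/(mN)$. For a random set $F\subseteq[1:N]$, coupled arbitrarily with $(X,Z)$, put $\|F\|={\rm E}|F|/N$. The variable $X_F$ consists of $F$ and the packets indexed by $F$; the same convention applies to $a_F$.

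A set has entropy at most $N$, and $H(a)\le H(a_F)+H(a_{F^c})$. Therefore
$$h(a_F)=\|F\|+O(\epsilon),\qquad h(X_F)\le2\|F\|+O(\epsilon),\tag{5}$$
and likewise for $b$ and $Z$. In particular, changing $F$ on a set of small expected density changes these normalized entropies by a small amount. It also follows that
$$h(a_F|a_{F'},a_{F''})\approx\|F\setminus(F'\cup F'')\|.\tag{6}$$

We need two lemmas about the graph, proved in Appendices C and D.

**Lemma 5.** *For any $k$, let $x,x'$ be random left packets and $z,z'$ random right packets, with any joint law. Choose a field $u$ of each packet, possibly at random, and call $1-H(u)/m$ its deficiency. Then*
$$I(x;z)\ge c\big(1-\xi_1-O(\epsilon)\big),\tag{7}$$
$$I(x,x';z,z')\ge c\big(1+{\rm P}\{x\ne x'\}-2\xi_1-2\xi_2-O(\epsilon)\big).\tag{8}$$
*Here $\xi_1$ is ${\rm P}\{(x,z)\notin E\}$ plus the deficiencies for $x$ and $z$, and $\xi_2$ is the same quantity for $(x',z')$.*

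Both bounds are linear, so they also hold with all entropies and mutual informations conditioned on another variable.

**Lemma 6.** *Assume (3). Let $P\subseteq[1:N]$ be fixed, and let $U$ be a function of $X_P$. There is a set $F\subseteq P$, determined by $(X,Z)$, such that*
$$h(X_F|U)=O(\epsilon),\qquad I(X_P;Z_P|U)\ge\tfrac{cN}2\big(h(Z_{P\setminus F})-O(\epsilon)\big).$$
*The set $F$ contains every $i\in P$ for which $X_i$ is a function of $U$. The same statement holds with $X$ and $Z$ exchanged.*

**Step 1: Closures.** Fix a set $T$. Apply Lemma 6 with the roles exchanged, $P=T$, and constant $U$. The resulting set has density $O(\epsilon)$ by (5), so
$$I(X_T;Z)\ge\tfrac{cN}2\big(h(X_T)-O(\epsilon)\big).$$

Next apply Lemma 6 with $P=[1:N]$ and $U=X_T$, and call the resulting set $\Gamma=\Gamma(T)$. It contains $T$. Adding the two bounds by the chain rule and using (3) gives
$$h(X_T)+h(Z_{\Gamma^c})\le1+O(\epsilon).$$

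On the other hand, $h(X_\Gamma|X_T)=O(\epsilon)$. Together with (5), this gives $h(X_T)\ge\|\Gamma\|-O(\epsilon)$ and $h(Z_{\Gamma^c})\ge1-\|\Gamma\|-O(\epsilon)$. Both inequalities must therefore be nearly tight. With errors $O(\epsilon)$,
$$h(X_T)\approx h(X_\Gamma)\approx\|\Gamma\|,\qquad h(Z_{\Gamma^c})\approx\|\Gamma^c\|.\tag{9}$$

Thus each of $X_T$, $X_\Gamma$, and $a_\Gamma$ determines the other two up to normalized entropy $O(\epsilon)$. Consequently,
$$h(X_{T_1\cup T_2})\approx\|\Gamma(T_1)\cup\Gamma(T_2)\|.\tag{10}$$
These statements can be averaged over sets independent of $(X,Z)$.

**Step 2: The entropy of a random subset.** Let $T$ contain each index independently with probability $t$, and let $\rho(t)=h(X_T|T)$. The function $\rho$ is 3-Lipschitz. We claim that
$$\rho(t)\approx2t-t^2.\tag{11}$$

Add to $T$ an independent set $T'$ of density $p$. Since $h(X_{T\cup T'})\le h(X_\Gamma)+2\|T'\setminus\Gamma\|+O(\epsilon)$, (9) gives
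$$1-\rho\big(t+p(1-t)\big)\ge(1-2p)(1-\rho(t))-O(\epsilon).$$
Let $J=\lceil\epsilon^{-1/2}\rceil$, and iterate along $t=j/J$ with $p=1/(J-j)$. For $j<J$, this yields
$$1-\rho(j/J)\ge\frac{(J-j)(J-j-1)}{J(J-1)}-O(j\epsilon).$$
Hence $\varphi(t):=2t-t^2-\rho(t)\ge-O(\sqrt\epsilon)$ for all $t$.

For the reverse bound, the chain rule in a uniformly random order gives
$$I(X;Z)\ge\int_0^1\sum_iI(X_i;Z_i|X_{T\setminus i})\,dt.$$
Apply (7) to each term. The deficiencies of the $b_i$ sum to $O(\epsilon N)$, because $H(b|X)\ge(m-2c)N$. For the $a_i$, we have
$$(1-t)\sum_iH(a_i|X_{T\setminus i})\ge H(a|X_T)\ge mN(1-\epsilon-\rho(t)).$$
Therefore, for $0<\tau<1$,
$$\tfrac12+O(\epsilon)\ge\int_0^{1-\tau}\frac{(1-t)^2+\varphi(t)-\epsilon}{1-t}\,dt.$$

It follows that $\int_0^{1-\tau}\max(\varphi,0)\,dt\le\tau^2/2+O(\sqrt\epsilon/\tau)$. Take $\tau=\epsilon^{1/6}$. Since $\varphi$ is 5-Lipschitz, we get $\varphi\le O(\epsilon^{1/6})$, which proves (11).

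**Step 3: Closures come from a matching.** For each outcome of $(X,Z)$ and each $i$, define the Boolean function
$$f_i(T)=\mathbf 1\{i\notin\Gamma(T\setminus i)\}.$$
Let $w_l$ be its Fourier weight at level $l$, averaged over $i$ and $(X,Z)$.

Let $T_1,T_2$ be uniform sets with coordinatewise correlation $\zeta\in\{0,\frac12,1\}$. An index avoids their union with probability $q=(1+\zeta)/4$. By (10) and (11),
$$q\sum_lw_l\zeta^l=1-\|\Gamma(T_1)\cup\Gamma(T_2)\|\approx q^2.$$
Thus $\sum_lw_l\zeta^l\approx(1+\zeta)/4$. The second difference over the three values of $\zeta$ gives $\sum_{l\ge2}w_l\approx0$.

The values $\zeta=1$ and $\zeta=0$ show that ${\rm E}_Tf_i$ has mean $\approx1/2$ and second moment $\approx1/4$. Hence almost all the functions $f_i$ are nearly balanced. By Theorem B, there are indices $\sigma i\ne i$, determined by $(X,Z)$, such that $f_i$ equals $\mathbf 1\{\sigma i\notin T\}$ or $\mathbf 1\{\sigma i\in T\}$, with average error at most $\delta$.

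The second form is rare. To see this, take independent uniform sets $T_1,T_2$, and put $T_3=T_1\triangle T_2$. By (6) and (9),
$$\|\Gamma(T_3)\setminus(\Gamma(T_1)\cup\Gamma(T_2))\|\approx0.$$
Up to the approximation error, an index of the second form lies in this set whenever $i\notin T_1\cup T_2$ and $\sigma i\in T_1\cap T_2$. That event has probability $1/16$. Hence, for uniform $T$,
$$\|\Gamma(T)\triangle(T\cup\sigma^{-1}T)\|\approx0.\tag{12}$$

Now let $F$ be any random set. Draw a fresh uniform $T$ and put $T'=T\triangle F$. Each of $T,T'$ is uniform and independent of $(X,Z)$. Since $T'\subseteq T\cup F$, (6) and (9) give
$$\|\Gamma(T')\setminus(\Gamma(T)\cup F)\|\lesssim h(X_F|a_F).$$
If $i\notin F$ and $\sigma i\in F$, then with probability $1/4$ both indices avoid $T$. In that case $\sigma i\in T'$, and (12) puts $i$ in the set on the left. Therefore
$$\|\sigma^{-1}F\setminus F\|\lesssim4h(X_F|a_F).\tag{13}$$

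Apply (13) to $F=T\cup\sigma^{-1}T$, with $T$ uniform. Its right side is $\approx0$ by (9) and (12). Each $i$ with $\sigma^2i\ne i$ belongs to $\sigma^{-1}F\setminus F$ with probability $1/8$. Such indices therefore have expected density at most $\delta$.

Redefine $\sigma i=i$ on these indices. Now $\sigma$ is an involution with at most $\delta N$ fixed points in expectation, and (13) still holds.

**Step 4: Removing the dependence on the packets.** The matching just constructed might reveal much information about $X$. We replace it with the matching of a copy.

Form a Markov chain
$$X\leftrightarrow Z\leftrightarrow X'\leftrightarrow Z'$$
in which $(X',Z)$ and $(X',Z')$ both have the law of $(X,Z)$. From now on, $\sigma$ is the involution obtained from $(X',Z')$. Data processing gives
$$I(\sigma;X),\ I(\sigma;Z)\le cN,\qquad I(X;Z|\sigma)\le I(X;Z).\tag{14}$$

For a uniform $T$, let $F$ and $F'$ be its closures on the $Z$ side, computed for $(X,Z)$ and $(X',Z)$, respectively. By Steps 1 and 2 with the roles exchanged,
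$$\|F\|\approx\|F'\|\approx h(Z_T)\approx3/4.$$
Both $b_F$ and $b_{F'}$ are nearly determined by $Z_T$. Hence (5) gives $\|F\triangle F'\|\approx0$.

By the second relation in (9), the complement of $F'$ makes the right side of (13), applied to $X'$, small. Since $\sigma$ is an involution, $F'$ is then nearly invariant under $\sigma$. It contains $T$, so it nearly contains $T\cup\sigma T$. The latter set also has density $\approx3/4$.

Thus both $F$ and $F'$ nearly equal $T\cup\sigma T$. Applying (9) to $F$ gives
$$h(Z_{T\cup\sigma T})\approx\tfrac34,\qquad h(X_{(T\cup\sigma T)^c})\approx\tfrac14.\tag{15}$$

**Step 5: Matched packets are equal.** Let $F_p$ contain each orbit of $\sigma$ independently with probability $p$, and put
$$\psi(p)=h(X_{F_p}|F_p,\sigma)-p.$$
This function is concave by submodularity of entropy. We have $\psi(0)=0$ and $\psi(1)\ge-O(\epsilon)$. Also $\psi(1/4)\lesssim0$ by (15), since $\sigma$ has few fixed points. Concavity now gives $\psi(p)\lesssim0$ for every $p$. The same argument applies to $Z$, using $p=3/4$.

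For an orbit $o$, let $\Omega_{o,p}=(X_{F_p\setminus o},Z_{F_p\setminus o})$. In the sums over orbits below, entropies are computed for a fixed value of $\sigma$ and then averaged.

By (3) and (14), both $H(a|Z,\sigma)$ and $H(b|X,\sigma)$ are at least $(m-3c)N$. Hence
$$(1-p)\,{\rm E}_\sigma\sum_o\sum_{i\in o}\big(m-H(a_i|\Omega_{o,p})\big)\le(1-p)mN-H(a|X_{F_p},Z,\sigma)\le\delta mN,$$
and likewise for $b$. Use this bound for $p\le1-\sqrt\delta$ and the trivial bound for larger $p$. The deficiencies, averaged over $i$ and $p$, are then at most a new $\delta$.

Finally, apply the chain rule to the orbits in random order, and apply (8) to each orbit of size two:
$$
\begin{aligned}
(\tfrac12+\epsilon)cN&\ge I(X;Z|\sigma)\ge\int_0^1{\rm E}_\sigma\sum_oI(X_o;Z_o|\Omega_{o,p})\,dp\\
&\ge\frac c2\Big(N+\sum_i{\rm P}\{X_i\ne X_{\sigma i}\}-\delta N\Big).
\end{aligned}
$$
Together with (14) and the bound on fixed points, this proves Lemma 4. ∎

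## VI. The Zhang–Berger Region and Repeated Games

*Proof of Theorem 2.* Take a sufficiently small absolute $\epsilon$, let $\mu=2/\epsilon$, and use packets with $k$ fields. Consider the game in which each question is one $m$-bit string and each answer is one packet. An answer is legal if one of its fields equals the question, and a pair is accepted if it lies in $E$. Form the source of this game.

Over $k$ rounds, the players can answer $(a_1,\dots,a_k,0)$ and $(b_1,\dots,b_k,\pi)$ in every round. By (G1) and Lemma 2,
$$R(0)\le H(S)+(1+\epsilon)c/k.$$

Suppose some distribution in (1) has $I(U;S)+I(\hat S_1;\hat S_2|U)<c/2$. Then $H(a|U),H(b|U)\ge m-c$, and Lemma 3 bounds the probability of rejection by $\eta$. The conditional form of (7) gives
$$I(\hat S_1;\hat S_2|U)\ge I(\alpha;\beta|U)\ge c(1-O(\epsilon))>c/2,$$
a contradiction. ∎

*Proof of Theorem 3.* Use the game from the proof of Theorem 1. If $M$ halts, then $e(G)\le(1+\epsilon)cg$ by (2).

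Conversely, suppose a deterministic strategy wins $n$ rounds with probability $p\ge2^{-(1+2\epsilon)cgn}$. Under the law conditioned on winning,
$$\big(2gnm-H(a^n)\big)+\big(2gnm-H(b^n)\big)+I(a^n;b^n)=\log(1/p).$$
All three terms are nonnegative, $I(\alpha^n;\beta^n)\le I(a^n;b^n)$, and no round is rejected. Corollary 2 applies, so $M$ halts.

Thus $e(G)\ge(1+2\epsilon)cg$ when $M$ does not halt. The gap $\epsilon cg$ can be made arbitrarily large. ∎

## VII. Conclusion

We showed that the two-description rate–distortion region of a finite memoryless source cannot be computed or approximated, and that the ZB region is not optimal. Both facts have the same cause: different source letters can reuse one correlation between the descriptions. Finding the best pattern of reuse is as hard as the halting problem.

Our distortion measures are constructed for this purpose. The results do not settle the binary source with Hamming distortion, or the logarithmic-loss case that governs the relay networks of [1].

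## Appendix A: Proof of Lemma 1

Include each edge independently with probability $2^{-c}$.

Property (G1) fails with probability at most $2^{2Kc}\exp(-2^{\epsilon c})$.

For (G2), the expected number of complete $K\times K^2$ subgraphs, in either orientation, is at most
$$2\cdot2^{(K-1)c(K+K^2)-cK^3}=2^{1-cK}.$$

For (G3), fix the two lists of pairs. Different index pairs $(i,j)$ involve disjoint sets of potential edges. The count is therefore a sum of at most $L^2$ independent indicators, each of mean at most $2^{-qc}$. By the Chernoff bound, it exceeds $2L^22^{-qc}$ with probability at most $\exp(-2^{4c}/3)$. There are only $\exp(O(Kc2^{3c}))$ choices of the lists.

All three failure probabilities tend to zero as $c\to\infty$. ∎

## Appendix B: Proof of Lemma 3

Let $\Theta=(\alpha^n,\beta^n)$, so that $H(\Theta)\le nh_0$. Let $B$ be the set of rejected rounds, and let $V$ list the strings $W_{\alpha_j\beta_j}$ of those rounds.

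Given $\Theta$, each reconstruction determines $V$. Hence
$$H(V|\Theta,U)\le I(\hat S_1^n;\hat S_2^n|\Theta,U)\le I(\hat S_1^n;\hat S_2^n|U)+nh_0.$$
Since $W^n$ is uniform,
$$H(V|\Theta,U)\ge\Lambda\,{\rm E}|B|-I(W^n;\Theta,U)\ge\Lambda\,{\rm E}|B|-nh_0-I(U;S^n).$$
Thus ${\rm E}|B|\le3nh_0/\Lambda\le\eta n$. ∎

## Appendix C: Proof of Lemma 5

Call the value of a packet *light* if its marginal probability is at most $2^{-9c}$. At most $2^{9c}$ values are not light. The chosen field $u$ therefore satisfies
$$H(u)\le1+9c+\log k+m\,{\rm P}\{\text{light}\}.$$
So the probability of not being light is at most the deficiency plus $O(\epsilon)$.

Let $A_q$ be the event that all four packets are light and $\{(x,z),(x',z')\}$ is a $q$-element subset of $E$. Let $Q$ be the product of the laws of $(x,x')$ and $(z,z')$.

Draw $L=2^{3c}$ independent samples from each of these two laws, and keep the samples whose two entries are light. Except with probability $4L^22^{-9c}$, the retained samples satisfy the disjointness condition of (G3). Taking the expectation of the count in (G3) gives
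$$Q(A_q)\le2\cdot2^{-qc}+4\cdot2^{-3c}\le3\cdot2^{-qc}.$$

Put $f=c\mathbf 1_{A_1}+2c\mathbf 1_{A_2}$. Then ${\rm E}_Q2^f\le7$, and the variational formula for relative entropy gives
$$I(x,x';z,z')\ge c\,{\rm P}(A_1)+2c\,{\rm P}(A_2)-3.$$

The event $A_1\cup A_2$ has probability at least $1-\xi_1-\xi_2-O(\epsilon)$. On this event, $x\ne x'$ implies $A_2$. Since $3\le\epsilon c$, this proves (8).

For (7), take $(x',z')=(x,z)$. Then ${\rm P}(A_1)\ge1-\xi_1-O(\epsilon)$. ∎

## Appendix D: Proof of Lemma 6

Write $X,Z$ for $X_P,Z_P$, and put $\theta=\epsilon/K^2$. Given $(Z,U)$, start with $F=\emptyset$ and repeat the following operation.

If some $i\in P\setminus F$ and some packet $v$ satisfy
$${\rm P}\{X_i=v\mid Z,U,\text{earlier answers}\}>\theta,$$
take the first such pair and ask whether $X_i=v$. If the answer is yes, add $i$ to $F$.

No question is repeated, so the process ends. Every index whose packet is determined by $U$ enters $F$.

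Each question succeeds with conditional probability greater than $\theta$, and there are at most $N$ successes. The binary string $\Pi$ of answers therefore has expected length at most $N/\theta$. Hence
$$H(\Pi,F)\le2N/\theta+1+N\le4\epsilon cN.$$
With $\Omega=(U,\Pi,F)$, it follows that
$$I(X;Z|\Omega)\le I(X;Z|U)+4\epsilon cN.\tag{16}$$

The pair $(Z,\Omega)$ determines $X_F$. Thus
$$H(X_F|U)\le H(\Pi,F)+I(X;Z|\Omega)\le2cN,$$
which proves the first bound.

Draw $K$ conditionally independent copies $X^{(1)},\dots,X^{(K)}$ of $X$ given $(Z,\Omega)$. Call $i\in P\setminus F$ *bad* if two copies agree at $i$, or if some copy is not adjacent to $Z_i$. By the stopping rule and (3), the expected number of bad indices is at most
$$(K^2\theta+K\eta)N=2\epsilon N.$$

At every other index in $P\setminus F$, (G2) leaves fewer than $K^2$ possibilities for $Z_i$. Describing the bad set and its packets explicitly gives
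$$H(Z_{P\setminus F}|X^{(1)},\dots,X^{(K)},\Omega)\le N+2N\log K+6\epsilon mN=O(\epsilon mN).$$
Also,
$$I(Z_{P\setminus F};\Omega)\le I(Z;U)+N+H(\Pi,F)\le2cN.$$

By conditional independence of the copies,
$$K\,I(X;Z|\Omega)\ge I(X^{(1)},\dots,X^{(K)};Z|\Omega)\ge mN\big(h(Z_{P\setminus F})-O(\epsilon)\big).$$
Since $Kc\le(2+2\epsilon)m$, combining this with (16) proves the second bound. ∎
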